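\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\setlist{nosep}
\setlist[enumerate]{label=\((\roman*)\)}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\DeclareMathOperator{\codim}{codim}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{slogan}[equation]{Slogan}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\title{Cassels' theorem for forms of arbitrary degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

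\begin{document}
\maketitle

\begin{abstract}
We prove that a real form in \(n\) variables with no complex singularities is never a sum of fewer than \(n\) squares of rational functions. This extends a theorem of Cassels from degree 2 to all even degrees, and it is sharp in each of them. More generally, the number of squares is at least the codimension of the complex singular locus. As an application, we compute the levels of the function fields of real Fermat hypersurfaces.
\end{abstract}

\section{Introduction}

Hilbert's 17th problem asked whether every non-negative real polynomial is a sum of squares of rational functions. Artin showed that it is \cite{Art27}, and Pfister showed that \(2^n\) squares suffice for polynomials in \(n\) variables \cite{Pfi67}. Proving that a given polynomial needs many squares is a problem of a different kind, because the denominators may be arbitrarily complicated. The basic result in this direction dates from 1964.

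\begin{theorem}[{\cite{Cas64}}]\label{thm:cassels}
The form \(x_1^2+\dots+x_n^2\) is not a sum of \(n-1\) squares in \(\RR(x_1,\dots,x_n)\).
\end{theorem}

Recall that the \emph{level} of a field is the least number of squares whose sum is \(-1\). Pfister proved that a finite level is a power of 2, and he used Theorem \ref{thm:cassels} to show that every power of 2 occurs.

\begin{corollary}[{\cite{Pfi65}}]\label{cor:pfister}
If \(n\geq3\) and \(2^m<n\leq 2^{m+1}\), then the function field of the real quadric \(x_1^2+\dots+x_n^2=0\) has level \(2^m\).
\end{corollary}

Our purpose is to extend these two results to forms of higher degree.

\begin{definition}\label{def:length}
The \emph{length} of an element of a field is the least number of squares whose sum it is, and is infinite if there is no such number. For a polynomial or holomorphic function \(f\), we write \(\Sigma(f)\) for the set of \emph{complex} points at which \(f\) and \(df\) both vanish. A form of degree at least 2 is \emph{nonsingular} if the projective hypersurface it defines is smooth. For a real form this means that \(\Sigma(f)=\{0\}\).
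\end{definition}

In these terms, Theorem \ref{thm:cassels} says that a nonsingular real quadratic form in \(n\) variables has length at least \(n\).

\begin{question}\label{q:main}
Does every nonsingular real form in \(n\) variables have length at least \(n\) in \(\RR(x_1,\dots,x_n)\)? For instance, can denominators be used to shorten \(x_1^4+\dots+x_n^4\)?
\end{question}

The familiar lower bounds in higher degree concern either specially constructed polynomials or very general ones. Cassels, Ellison and Pfister showed that the Motzkin polynomial has length 4 \cite{CEP71}. Colliot-Th\'el\`ene used the Noether--Lefschetz theorem to prove the same for very general positive ternary forms of degree at least 6 \cite{CT93}. In contrast, Benoist proved that the forms of length at most 3 are dense among non-negative ternary forms \cite{Ben18}. Kucharz \cite{Kuc91} and Grimm \cite{Gri15} showed that a formally real function field of transcendence degree \(d\) contains some sum of squares of length greater than \(d\). As far as we know, Question \ref{q:main} has not been answered for general \(n\), even for Fermat forms. We answer it affirmatively.

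\begin{theorem}[{Corollary \ref{cor:forms}}]\label{thm:main}
Let \(f\in\RR[x_1,\dots,x_n]\) be a non-zero form of positive degree. If \(f\) is a sum of \(r\) squares in \(\RR(x_1,\dots,x_n)\), then
\[ r\geq\codim_{\CC^n}\Sigma(f). \]
In particular every nonsingular form has length at least \(n\), and \(x_1^{2e}+\dots+x_n^{2e}\) has length exactly \(n\) for all \(e\geq1\).
\end{theorem}

Thus the forms of length less than \(n\) lie on the discriminant, and they are nowhere dense among the non-negative forms of a given degree. The counterpart of Corollary \ref{cor:pfister} is as follows.

\begin{corollary}[{Corollary \ref{cor:level}}]\label{cor:level-intro}
Suppose \(n\geq3\) and \(2^m<n\leq2^{m+1}\). The function field of every smooth hypersurface in \(\PP^{n-1}_\RR\) has level at least \(2^m\). Equality holds for the Fermat hypersurface of every even degree.
\end{corollary}

When the degree is congruent to 2 modulo 4, this corollary can also be extracted from Rost's degree formula \cite{Mer03}. Theorem \ref{thm:main} is the finer statement, since levels only distinguish between powers of 2.

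Neither homogeneity nor projective space is essential. We prove a local version of Theorem \ref{thm:main}, and a version on arbitrary projective varieties. Over \(\RR\), the latter shows that every smooth divisor in an ample class \(2L\) witnesses the bound of Kucharz and Grimm, provided its equation is a sum of squares.

\begin{theorem}[{Theorems \ref{thm:local} and \ref{thm:global}}]\label{thm:local-global}\leavevmode
\begin{enumerate}
\item Let \(f\neq0\) be a convergent real power series with \(f(0)=0\). If \(f\) is a sum of \(r\) squares in the fraction field of \(\RR[[x_1,\dots,x_n]]\), then \(\Sigma(f)\) has codimension at most \(r\) at the origin.
\item Let \(X\) be a smooth, projective, connected real variety of dimension \(d\) with \(X(\RR)\neq\emptyset\), and let \(L\) be an ample line bundle on \(X\). A non-zero section of \(L^{\otimes2}\) with smooth zero scheme is not a sum of \(d\) squares of rational sections of \(L\).
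\end{enumerate}
\end{theorem}

The proofs of these results are topological. Cassels' theorem also has a version over arbitrary fields, and we extend that version in half of the even degrees by a separate algebraic argument.

\begin{theorem}[{Section \ref{sec:fields}}]\label{thm:fields}
Let \(e\) be an odd positive integer and let \(k\) be a field in which \(2e\) is invertible. If an anisotropic quadratic form \(q\) over \(k\) represents a nonsingular form \(f\in k[x_1,\dots,x_n]\) of degree \(2e\) over \(k(x_1,\dots,x_n)\), then \(\dim q\geq n\).
\end{theorem}

We do not know whether Theorem \ref{thm:fields} holds for even \(e\) over every such field. We should also stress that our results determine the \emph{smallest} length of a nonsingular form. They do not determine the largest length of a non-negative form, which is Pfister's problem.

Theorems \ref{thm:main} and \ref{thm:local-global} follow from a single criterion, Theorem \ref{thm:criterion}. For two squares the criterion amounts to the observation that \(g^2+h^2=(g+ih)(g-ih)\), so that a smooth zero divisor is either empty or disconnected. In general it can be summarized as follows.

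\begin{slogan}
If a sum of \(r\) squares has a smooth zero divisor, then that divisor differs from the ambient manifold in relative cohomology of degree less than \(r\), whatever denominators are allowed.
\end{slogan}

\subsection{Overview}

It helps to see first why the obvious arguments fail. If \(f=g_1^2+\dots+g_r^2\) with the \(g_i\) \emph{forms}, then \(\Sigma(f)\) contains \(V(g_1,\dots,g_r)\), and Theorem \ref{thm:main} is Krull's height theorem. But denominators cannot be removed. There are sums of squares of polynomials whose length in the polynomial ring is arbitrarily large compared with their length in the function field \cite{CDLR82}, and denominators may be unavoidable even locally \cite{Ben22}. Cassels removes them one variable at a time. His induction shows that adding the square of a new variable raises the length by one, and it does not carry over to higher powers of that variable.

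Instead we regard \((g_1,\dots,g_r)\) as a rational section of the family of affine quadrics
\[ W=\{y_1^2+\dots+y_r^2=f\}\longrightarrow M, \]
where \(M\) is the complex manifold on which \(f\) lives, with \(\Sigma(f)\) removed. The total space \(W\) is smooth, and the closure of the section is a cycle of codimension \(r-1\). This cycle has a class in cohomology equivariant for complex conjugation, however bad the poles of the \(g_i\) may be. Over a general real point of \(M\) the real points of the fiber form a sphere, and the section passes through one point of it. This prevents the class from being pulled back from \(M\). On the other hand, the fibers of \(W\) are homotopy spheres which collapse precisely over \(Y=\{f=0\}\), so the difference between the cohomology of \(W\) and that of \(M\) is a shift of \(H^*(M,Y)\). Lefschetz theorems make this difference vanish in a range, and we obtain a lower bound on \(r\).

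Several of the ingredients have a history. Dai, Lam and Peng used the Borsuk--Ulam theorem to compute levels of rings \cite{DLP80}, where no denominators occur. The equivariant cycle class and its relation to the real locus are due to Krasnov \cite{Kra94}; see also \cite[\S1]{BW20}. Equivariant cohomology, Lefschetz theorems and Steenrod operations have been applied to sums of squares in function fields by Benoist \cite{Ben17,BenSt}, following \cite{CT93}. Those applications study a hypersurface or a double cover attached to \(f\). Working with \(W\) is what lets us treat values of \(r\) that are not close to a power of 2.

Section \ref{sec:equivariant} collects the facts we need about equivariant cohomology, and Section \ref{sec:quadrics} proves the criterion. The applications to real forms are in Section \ref{sec:applications}, and Theorem \ref{thm:fields} is proved in Section \ref{sec:fields}. Appendix \ref{sec:examples} shows by examples that the bounds are sharp and that the hypotheses are needed.

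\section{Equivariant cohomology and classes of cycles}\label{sec:equivariant}

\subsection{Definitions and basic properties}

All cohomology has coefficients in \(\FF_2\). Let \(G=\operatorname{Gal}(\CC/\RR)\). For a \(G\)-space \(T\) we write \(H^*_G(T)=H^*(T\times_GEG)\). Then \(H_G^*(\mathrm{pt})=\FF_2[\omega]\), where \(\omega\) has degree 1 and is the Euler class of the sign representation. If \(G\) acts trivially on \(T\), then \(H_G^*(T)=H^*(T)[\omega]\).

\begin{definition}\label{def:real}
A \emph{Real manifold} is a complex manifold \(M\) on which \(G\) acts by an antiholomorphic involution. Its fixed locus is denoted \(M(\RR)\). A \emph{Real line bundle} is a holomorphic line bundle with a compatible antiholomorphic involution that is antilinear on fibers. A holomorphic or meromorphic section is \emph{Real} if it is \(G\)-invariant.
\end{definition}

Near a point of \(M(\RR)\), the pair \((M,M(\RR))\) looks like \((\CC^n,\RR^n)\). Hence \(M(\RR)\), if it is non-empty, is not contained in any nowhere dense analytic subset of \(M\).

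For a continuous map \(T\to T'\) we write \(H^*(T',T)\) for the relative cohomology of the mapping cylinder.

\begin{lemma}\label{lem:connectivity}
Let \(T\to T'\) be an equivariant map of \(G\)-manifolds such that \(H^i(T',T)=0\) for all \(i\leq a+1\). Then \(H^a_G(T')\to H^a_G(T)\) is surjective.
\end{lemma}

\begin{proof}
The spectral sequence \(H^p(G,H^i(T',T))\Rightarrow H_G^{p+i}(T',T)\) shows that \(H_G^{a+1}(T',T)=0\). Now apply the long exact sequence of the pair.
\end{proof}

\subsection{Cycle classes and real points}

Let \(\Gamma\) be a closed \(G\)-stable complex submanifold of codimension \(c\) in a Real manifold \(W\). The equivariant Thom class of its normal bundle lies in \(H_G^{2c}(W,W\setminus\Gamma)\), and we denote its image in \(H_G^{2c}(W)\) by \([\Gamma]\). This construction commutes with restriction to \(G\)-stable complex submanifolds transverse to \(\Gamma\). The next two lemmas are special cases of the theory in \cite{Kra94}, and we include their short proofs.

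\begin{lemma}\label{lem:extension}
Let \(W\) be a Real manifold and let \(A\subseteq W\) be a closed \(G\)-stable analytic subset of codimension at least \(c+1\). Then \(H_G^{2c}(W)\to H_G^{2c}(W\setminus A)\) is surjective.
\end{lemma}

\begin{proof}
Filter \(A\) by its successive singular loci. The Thom isomorphism on each stratum shows that \(H^i(W,W\setminus A)=0\) for \(i<2c+2\), so Lemma \ref{lem:connectivity} applies.
\end{proof}

\begin{lemma}\label{lem:sphere}
Let \(r\geq1\), let \(Q=\{y_1^2+\dots+y_r^2=1\}\subseteq\CC^r\), and let \(p\) be a point of the sphere \(S=Q(\RR)\). Then the restriction of \([p]\in H_G^{2r-2}(Q)\) to \(S\) does not lie in the image of \(H_G^*(\mathrm{pt})\to H_G^*(S)\).
\end{lemma}

\begin{proof}
A neighborhood of \(p\) in \(Q\) is equivariantly diffeomorphic to \(T_pS\oplus iT_pS\), with \(S\) corresponding to the first summand. The second summand is a sum of \(r-1\) sign representations, so its Euler class is \(\omega^{r-1}\). The Thom class of a direct sum restricts on the first summand to the Thom class of that summand times the Euler class of the other. Therefore
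\[ [p]|_S=\eta\cdot\omega^{r-1}\in H^*(S)[\omega], \]
where \(\eta\in H^{r-1}(S)\) is the ordinary class of the point \(p\) in the compact manifold \(S\). The class \(\eta\) is not a multiple of \(1\). This is clear for \(r\geq2\), and for \(r=1\) it holds because \(S\) consists of two points.
\end{proof}

\section{The quadric fibration of a function}\label{sec:quadrics}

Throughout this section \(M\) is a connected Real manifold of dimension \(n\), \(L\) is a Real line bundle on \(M\), and \(f\) is a non-zero Real holomorphic section of \(L^{\otimes2}\). We let \(Y\subseteq M\) be the zero set of \(f\) and \(j\colon M\setminus Y\to M\) the inclusion, so that \(H^i(M,Y)=H^i(M,j_!\FF_2)\). The subset \(\Sigma(f)\subseteq Y\) is defined using local trivializations of \(L\). For \(r\geq1\) we put
\[ W=\{(m,y_1,\dots,y_r)\mid m\in M,\ y_i\in L_m,\ y_1^2+\dots+y_r^2=f(m)\}, \]
with projection \(\pi\colon W\to M\). A singular point of \(W\) must have \(y=0\) and \(m\in\Sigma(f)\). So if \(\Sigma(f)=\emptyset\), then \(W\) is a Real manifold of dimension \(n+r-1\).

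\subsection{Retracting onto vanishing spheres}

The map \(\pi\) is not proper for \(r\geq2\), but it can be replaced by a proper map up to homotopy. Write \(q(y)=\sum y_i^2\) and \(|y|^2=\sum|y_i|^2\) for \(y\in\CC^r\), and let
\[ K_0=\{\lambda u\mid\lambda\in\CC,\ u\in\RR^r\}=\{y\in\CC^r\mid |y|^2=|q(y)|\}. \]

\begin{lemma}\label{lem:retraction}
There is a strong deformation retraction \((\rho_t)_{t\in[0,1]}\) of \(\CC^r\) onto \(K_0\) such that \(q(\rho_t(y))=q(y)\) and \(\rho_t(\lambda y)=\lambda\rho_t(y)\) for all \(\lambda\in\CC\).
\end{lemma}

\begin{proof}
For \(y\neq0\) set
\[
\alpha=\left(\frac{2|q(y)|+t^2\bigl(|y|^2-|q(y)|\bigr)}{|y|^2+|q(y)|}\right)^{1/2},
\qquad
\rho_t(y)=\frac{\alpha+t}{2}\,y+\frac{\alpha-t}{2}\,\frac{q(y)}{|q(y)|}\,\bar y .
\]
When \(q(y)=0\) we have \(\alpha=t\), and we take the second term to be zero. With this convention \(\rho_t(y)\) is continuous in \((t,y)\) for \(y\neq0\). Since \(t\leq\alpha\leq1\) we have \(|\rho_t(y)|\leq|y|\), so it extends continuously by \(\rho_t(0)=0\). The formula shows that \(\rho_1\) is the identity and that \(\rho_t(\lambda y)=\lambda\rho_t(y)\).

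It remains to check that \(\rho_t\) preserves \(q\), that it fixes \(K_0\) pointwise, and that \(\rho_0\) takes values in \(K_0\). If \(q(y)=0\), then \(\rho_t(y)=ty\) and all three claims are clear. Otherwise we may rescale \(y\) so that \(q(y)=1\). Then \(y=a+ib\) with \(a,b\in\RR^r\) orthogonal and \(|a|^2-|b|^2=1\), and the definitions give
\[ \rho_t(y)=\alpha a+itb,\qquad \alpha^2|a|^2=1+t^2|b|^2. \]
Hence \(q(\rho_t(y))=1\) and \(\rho_0(y)\in\RR^r\). If \(y\in K_0\), then \(b=0\) and \(\alpha=1\), so \(\rho_t(y)=y\).
\end{proof}

\begin{lemma}\label{lem:shift}
The relative cohomology of \(\pi\) satisfies \(H^i(M,W)\simeq H^{i-r}(M,Y)\) for all \(i\).
\end{lemma}

\begin{proof}
Since \(\rho_t\) commutes with scalars, it defines a fiberwise homotopy on \(L^{\oplus r}\), and since it preserves \(q\), this homotopy preserves \(W\). So \(W\) retracts over \(M\) onto the closed subspace
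\[ K=\{(m,wu)\mid w\in L_m,\ w^2=f(m),\ u\in S^{r-1}\}. \]
In a local trivialization we have \(|y|^2=|f|\) on \(K\), so the projection \(\kappa\colon K\to M\) is proper. It is a locally trivial \(S^{r-1}\)-bundle over \(M\setminus Y\), and its fibers over \(Y\) are points.

By proper base change, the cone of \(\FF_2\to R\kappa_*\FF_2\) has a single cohomology sheaf, in degree \(r-1\). This sheaf has zero stalks on \(Y\) and is locally constant of rank one on \(M\setminus Y\). A local system of rank one over \(\FF_2\) is constant, so we get a distinguished triangle
\[ \FF_2\longrightarrow R\kappa_*\FF_2\longrightarrow j_!\FF_2[1-r]\xrightarrow{+1}. \]
Taking cohomology proves the lemma.
\end{proof}

\subsection{The case of a smooth divisor}

\begin{theorem}\label{thm:smooth}
Assume that \(M(\RR)\neq\emptyset\) and \(\Sigma(f)=\emptyset\). If \(f=g_1^2+\dots+g_r^2\) for Real meromorphic sections \(g_i\) of \(L\), then \(H^i(M,Y)\neq0\) for some \(i\leq r-1\).
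\end{theorem}

\begin{proof}
Suppose that \(H^i(M,Y)=0\) for all \(i\leq r-1\). By Lemma \ref{lem:shift} we have \(H^i(M,W)=0\) for \(i\leq2r-1\), so by Lemma \ref{lem:connectivity}
\begin{equation}\label{eq:surjective}
\pi^*\colon H_G^{2r-2}(M)\longrightarrow H_G^{2r-2}(W)\quad\text{is surjective.}
\end{equation}

Let \(P\subseteq M\) be the union of the polar sets of the \(g_i\). It is a nowhere dense \(G\)-stable analytic subset. Let \(\Gamma\subseteq W\) be the graph of \(g=(g_1,\dots,g_r)\) over \(M\setminus P\), and let \(Z\) be its closure in \(W\). If \(g_i=p_i/h\) locally, then \(Z\) is locally the union of those irreducible components of \(\{hy_i=p_i\text{ for all }i\}\) that are not contained in \(\{h=0\}\). Thus \(Z\) is analytic of pure dimension \(n\). The set
\[ A=Z\setminus\Gamma=Z\cap\pi^{-1}(P) \]
is analytic and nowhere dense in \(Z\), so it has codimension at least \(r\) in \(W\). Now \(\Gamma\) is a closed \(G\)-stable submanifold of \(W\setminus A\) of codimension \(r-1\). By Lemma \ref{lem:extension}, its class extends to a class \(\gamma\in H_G^{2r-2}(W)\).

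Choose a point \(x\in M(\RR)\) outside \(P\cup Y\). The vectors \(g_i(x)\) are real and not all zero, so \(f(x)\) is the square of a real basis vector of \(L_x\). This basis identifies the fiber \(W_x\) equivariantly with the quadric \(Q\) of Lemma \ref{lem:sphere}, and it identifies \(p=g(x)\) with a point of the sphere \(S\). The fiber \(W_x\) is disjoint from \(A\). Because \(\Gamma\) is a section of \(\pi\) near \(x\), it meets \(W_x\) transversally, and only at \(p\). Hence \(\gamma|_{W_x}=[p]\).

By \eqref{eq:surjective}, the class \(\gamma\) is pulled back from \(M\). Since \(\pi(S)=\{x\}\), the class \(\gamma|_S=[p]|_S\) is pulled back from a point. This contradicts Lemma \ref{lem:sphere}.
\end{proof}

\subsection{Removing the singular locus}

The codimension of an analytic set means the least codimension of one of its components. The empty set has infinite codimension.

\begin{lemma}\label{lem:removal}
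Let \(\Sigma\subseteq M\) be a closed analytic subset of codimension at least \(c\). Then the restriction \(H^i(M,Y)\to H^i(M\setminus\Sigma,Y\setminus\Sigma)\) is surjective for \(i\leq c-2\).
\end{lemma}

\begin{proof}
We use two standard facts about perverse sheaves on complex analytic spaces; see \cite[\S10.3]{KS90} or \cite[\S\S5.1--5.2]{Dim04}. First, \(Y\) is locally defined by one equation, so \(j\) is a Stein open immersion and \(j_!\FF_2[n]\) is perverse. Second, if \(\mathcal P\) is perverse and \(\Sigma\) is closed analytic of dimension at most \(s\), then the local cohomology sheaves \(\mathcal H^a_\Sigma(\mathcal P)\) vanish for \(a<-s\).

Taking \(s=n-c\), we find that \(\mathcal H_\Sigma^a(j_!\FF_2)=0\) for \(a<c\). Hence \(H_\Sigma^a(M,j_!\FF_2)=0\) for \(a<c\), and the lemma follows from the exact sequence
\[ H^i(M,j_!\FF_2)\longrightarrow H^i(M\setminus\Sigma,j_!\FF_2)\longrightarrow H_\Sigma^{i+1}(M,j_!\FF_2).\qedhere \]
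\end{proof}

\begin{theorem}\label{thm:criterion}
Assume that \(M(\RR)\neq\emptyset\) and that \(f\) is a sum of \(r\) squares of Real meromorphic sections of \(L\). Then at least one of the following holds:
\begin{enumerate}
\item \(\codim_M\Sigma(f)\leq r\);
\item \(H^i(M,Y)\neq0\) for some \(i\leq r-1\).
\end{enumerate}
\end{theorem}

\begin{proof}
Suppose that both fail, and put \(M'=M\setminus\Sigma(f)\). This is a connected Real manifold with a real point, on which \(f\) and \(df\) have no common zero. Lemma \ref{lem:remov al-placeholder} is not needed beyond the case \(c=r+1\) of Lemma \ref{lem:removal}, which gives \(H^i(M',Y\cap M')=0\) for \(i\leq r-1\). This contradicts Theorem \ref{thm:smooth} for \(M'\).
\end{proof}

\section{Applications to sums of squares}\label{sec:applications}

\subsection{Power series and forms}

\begin{theorem}\label{thm:local}
Let \(f\neq0\) be a convergent real power series in \(x_1,\dots,x_n\) with \(f(0)=0\). If \(f\) is a sum of \(r\) squares in the fraction field of \(\RR[[x_1,\dots,x_n]]\), then the germ of \(\Sigma(f)\) at the origin has codimension at most \(r\).
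\end{theorem}

\begin{proof}
Write \(h^2f=p_1^2+\dots+p_r^2\) with formal power series \(h\neq0\) and \(p_i\). By M.~Artin's approximation theorem \cite{Art68}, this equation has convergent real solutions that agree with the given one to any prescribed order. So we may assume that \(h\) and the \(p_i\) converge, with \(h\) still non-zero.

Let \(M\subseteq\CC^n\) be a small open ball about the origin on which all these series converge, and let \(L\) be trivial. If the ball is small enough, then the codimension of \(\Sigma(f)\) in \(M\) equals that of its germ at the origin. Moreover \(Y=\{f=0\}\cap M\) is then contractible, by the local conic structure of analytic sets. Thus \(H^*(M,Y)=0\), and the first alternative of Theorem \ref{thm:criterion} must hold.
\end{proof}

\begin{corollary}\label{cor:forms}
Let \(f\in\RR[x_1,\dots,x_n]\) be a non-zero form of positive degree. Then the length of \(f\) in \(\RR(x_1,\dots,x_n)\) is at least \(\codim\Sigma(f)\). Moreover, for all positive integers \(e_1,\dots,e_n\), the polynomial \(x_1^{2e_1}+\dots+x_n^{2e_n}\) has length exactly \(n\).
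\end{corollary}

\begin{proof}
For a form, every component of \(\Sigma(f)\) is a cone and so passes through the origin. For the second polynomial, \(\Sigma=\{0\}\). Both lower bounds now follow from Theorem \ref{thm:local}.
\end{proof}

\begin{remark}\label{rem:tarski}
Corollary \ref{cor:forms} remains true over any formally real field, with \(\Sigma(f)\) taken over an algebraic closure. Indeed, we may pass to a real closure. Once \(n\), \(r\) and the degrees of all polynomials in an identity \(h^2f=\sum p_i^2\) are bounded, the assertion is a first-order sentence, and the Tarski--Seidenberg principle applies.
\end{remark}

\subsection{Ample divisors}

\begin{theorem}\label{thm:global}
Let \(X\) be a smooth, projective, connected real variety of dimension \(d\) with \(X(\RR)\neq\emptyset\), let \(L\) be an ample line bundle on \(X\), and let \(f\) be a non-zero section of \(L^{\otimes2}\). If \(f\) is a sum of \(r\) squares of rational sections of \(L\), then
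\[ r\geq\min\{d+1,\ \codim\Sigma(f)\}. \]
\end{theorem}

\begin{proof}
The manifold \(M=X(\CC)\) is connected, because \(X\) is connected and has a real point. The complement \(M\setminus Y\) is smooth and affine of dimension \(d\). By the Andreotti--Frankel theorem \cite{AF59}, it has no homology in degrees above \(d\). Poincar\'e duality gives
\[ H^i(M,Y)=H_c^i(M\setminus Y)\simeq H_{2d-i}(M\setminus Y)=0\qquad\text{for }i\leq d-1. \]
So if \(r\leq d\), the second alternative of Theorem \ref{thm:criterion} fails, and the first must hold.
\end{proof}

\subsection{Levels of function fields}

We pass from lengths to levels by means of Knebusch's norm theorem.

\begin{theorem}[{\cite{Kne73}}]\label{thm:norm}
Let \(q\) be an anisotropic quadratic form over a field \(k\) of characteristic different from 2. Let \(f\in k[x_1,\dots,x_n]\) be irreducible, with leading coefficient 1 for the lexicographic order. If \(q\) is hyperbolic over the fraction field of \(k[x_1,\dots,x_n]/(f)\), then \(q\simeq fq\) over \(k(x_1,\dots,x_n)\).
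\end{theorem}

\begin{corollary}\label{cor:level}
Let \(Y\subseteq\PP_\RR^{n-1}\) be a smooth hypersurface, where \(n\geq3\) and \(2^m<n\leq2^{m+1}\). Then \(\RR(Y)\) has level at least \(2^m\), with equality if \(Y\) is defined by \(x_1^{2e}+\dots+x_n^{2e}\).
\end{corollary}

\begin{proof}
We may assume that the level \(s\) is finite, so that it is a power of 2. Let \(f\) be the equation of \(Y\), scaled to have leading coefficient 1. It is irreducible because \(Y\) is smooth and \(n\geq3\). It has degree at least 2, since a hyperplane has a function field of infinite level.

The sum of \(2s\) squares is a Pfister form. It is isotropic over \(\RR(Y)\), and hence hyperbolic over \(\RR(Y)\) and all its extensions \cite[Ch.~X]{Lam05}. This form represents 1, so by Theorem \ref{thm:norm} it represents \(f\) over \(\RR(x_1,\dots,x_n)\). Corollary \ref{cor:forms} gives \(2s\geq n>2^m\), and therefore \(s\geq2^m\).

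In the Fermat case \(-1\) is visibly a sum of \(n-1\) squares. Then \(s<2^{m+1}\), so \(s=2^m\).
\end{proof}

\section{Forms over arbitrary fields}\label{sec:fields}

Over a general field there is no real sphere on which to detect a section. We use the parity of degrees of closed points instead.

\begin{lemma}\label{lem:parity}
Let \(D\) be an even positive integer that is invertible in a field \(k\). Let \(\varphi(z_1,\dots,z_r)\) and \(f(x_1,\dots,x_n)\) be nonsingular forms of degree \(D\) over \(k\), with \(1\leq r<n\). Assume that every closed point of \(B=\{\varphi=0\}\subseteq\PP^{r-1}\) has even degree. Then the equation \(\varphi(w)=f/x_1^D\) has no solution in any extension of odd degree of \(K=k(x_2/x_1,\dots,x_n/x_1)\).
\end{lemma}

\begin{proof}
Let \(V\subseteq\PP^{n+r-1}\) be the hypersurface \(\varphi(z)=f(x)\), and let \(H\) be its hyperplane class. By Euler's relation the partial derivatives of \(\varphi\) have no non-trivial common zero, and the same is true for \(f\). Hence \(V\) is smooth, of dimension \(n+r-2\).

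Suppose that \(w=(w_1,\dots,w_r)\) is a solution with \(K'=K(w_1,\dots,w_r)\) of odd degree over \(K\). Let \(Z\subseteq V\) be the closure of the point
\[ (1:x_2/x_1:\dots:x_n/x_1:w_1:\dots:w_r). \]
Then \(Z\) is integral with function field \(K'\), so it has dimension \(n-1\) and codimension \(r-1\) in \(V\). Since \(r<n\), we have \(2(r-1)<\dim V\). By the weak Lefschetz theorem \cite[VI.7.1]{Mil80}, the group \(H^{2r-2}_{\text{\'et}}(V_{\bar k},\FF_2)\) is generated by \(H^{r-1}\). It follows that the degree \((H^{n-1}\cdot Z)\) is congruent modulo 2 to a multiple of \(\deg V=D\). In other words, it is even.

Let \(Z'\to Z\) be the blowup of the ideal \((x_1,\dots,x_n)\), with exceptional Cartier divisor \(E\), which may be empty. The coordinates \(x_i\) define a morphism \(Z'\to\PP^{n-1}\) of degree \([K':K]\), and the hyperplane class pulls back along it to \(H-E\). On \(Z'\) we therefore have
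\[ [K':K]=(H-E)^{n-1}=H^{n-1}-E\cdot\sum_{a=0}^{n-2}H^a(H-E)^{n-2-a}. \]
The first term on the right is even by the previous paragraph. The second is the degree of a zero-cycle on \(E\). Since \(E\) maps to \(V\cap\{x=0\}=B\), all its closed points have even degree, so the second term is even too. This contradicts the assumption that \([K':K]\) is odd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fields}]
Diagonalize \(q=a_1y_1^2+\dots+a_ry_r^2\), and suppose that \(r<n\). Let \(K\) be as in Lemma \ref{lem:parity}. By hypothesis \(q\) represents \(f/x_1^{2e}\in K\) over the purely transcendental extension \(K(x_1)\). As \(K\) is infinite, we can specialize \(x_1\) to obtain \(u_1,\dots,u_r\in K\) with \(\sum a_iu_i^2=f/x_1^{2e}\).

Put \(\varphi=a_1z_1^{2e}+\dots+a_rz_r^{2e}\), which is nonsingular. Raising the coordinates to the power \(e\) maps \(\{\varphi=0\}\) to the anisotropic quadric \(\{q=0\}\). By Springer's theorem \cite[Ch.~VII]{Lam05} this quadric has no closed point of odd degree, and so neither does \(\{\varphi=0\}\).

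The \(K\)-algebra \(K[w_1,\dots,w_r]/(w_1^e-u_1,\dots,w_r^e-u_r)\) has odd dimension \(e^r\), so one of its residue fields has odd degree over \(K\). In that field \(\varphi(w)=f/x_1^{2e}\), contradicting Lemma \ref{lem:parity}.
\end{proof}

\begin{remark}
Only the last paragraph uses that \(e\) is odd. For even \(e\), the conclusion still holds whenever \(q\) is definite at some ordering of \(k\), by Remark \ref{rem:tarski} applied over the corresponding real closure.
\end{remark}

\appendix

\section{Sharpness, and the need for the hypotheses}\label{sec:examples}

We begin by checking that Theorem \ref{thm:main} is sharp for every value of the codimension and in every even degree.

\begin{example}
Fix \(e\geq1\) and \(1\leq r\leq n\), and let \(f=g_1^2+\dots+g_r^2\), where the \(g_i\) are real forms of degree \(e\). The condition \(\codim\Sigma(f)\geq r\) is Zariski open in the coefficients of the \(g_i\), and it holds for \(g_i=x_i^e\). So for general \(g_i\), both the length of \(f\) and the codimension of \(\Sigma(f)\) equal \(r\). Denominators therefore never shorten a general sum of at most \(n\) squares of forms.
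\end{example}

The local statement involves the \emph{complex} singular locus near a \emph{real} zero. Both adjectives matter.

\begin{example}
The only real zero of \((x_1^2+\dots+x_n^2)^2\) is the origin, but this form has length 1.

In the other direction, let \(g=(x_1-i)^2+x_2^2+\dots+x_n^2\), and let \(\bar g\) be the polynomial with conjugate coefficients. Then \(f=g\bar g\) is a sum of two squares of real polynomials. Since \(\bar g(i,0,\dots,0)=-4\), the non-real point \((i,0,\dots,0)\) is isolated in \(\Sigma(f)\), however large \(n\) is.
\end{example}

Finally, Theorem \ref{thm:global} needs both ampleness and the existence of a real point.

\begin{example}
On \(\PP^1\times\PP^{d-1}\), the section \(s_0^2+s_1^2\) of \(\mathcal O(2,0)\) has a smooth zero scheme and is a sum of two squares. As Theorem \ref{thm:smooth} predicts, its complex zero locus is disconnected.

Now let \(C\) be the real conic without real points and let \(X=C\times\PP^{d-1}\). In \(\RR(X)\) the element \(-1\) is a sum of two squares. The identity
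\[ a=\Bigl(\frac{a+1}{2}\Bigr)^2-\Bigl(\frac{a-1}{2}\Bigr)^2 \]
then shows that every element of \(\RR(X)\) is a sum of three squares, for every \(d\).
\end{example}

\end{document}
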